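\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Phase Coexistence on $\Z^2$ Implies Inapproximability\\ for the Planar Hard-Core Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On graphs of bounded degree, approximating the hard-core partition function becomes NP-hard exactly where the model on the regular tree has a phase transition. For planar graphs the natural counterpart of the tree is the square lattice, whose transition is predicted to occur at activity $\lambda\approx3.796$. The best planar hardness result we know, due to Goldberg, Jerrum and McQuillan, requires $\lambda\ge312$.

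We prove that approximation is NP-hard on planar graphs of maximum degree four at \emph{every} activity for which $\Z^2$ has multiple Gibbs states. In particular it is NP-hard for all $\lambda>5.3506$. The proof builds on an idea of Blanca, Galvin, Randall and Tetali: identify the phase through crossings of large boxes, so that only long faults have to be controlled. We show that coexistence alone makes long faults exponentially unlikely, and that this is enough to build a planar gadget.
\end{abstract}

\section{Introduction}

The hard-core model on a finite graph $G$ with activity $\lambda>0$ gives each independent set $I$ probability $\lambda^{|I|}/Z(G)$, where $Z(G)=\sum_I\lambda^{|I|}$ is the partition function. On an infinite graph the model may have several Gibbs states, and we then speak of \emph{phase coexistence}.

For graphs of maximum degree $\Delta$, coexistence and computational hardness are known to go together. Weitz \cite{weitz} gave an approximation scheme for $Z(G)$ below the critical activity of the $\Delta$-regular tree, which is $27/16$ when $\Delta=4$. Sly \cite{sly} showed that approximation is NP-hard just above the critical activity. Sly and Sun \cite{slysun} and Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{gsv} extended this to the whole coexistence region. These reductions use random bipartite graphs as gadgets, and so they say nothing about planar inputs.

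Goldberg, Jerrum and McQuillan \cite{gjm} found a planar gadget, namely a cylinder cut from the square lattice. They proved that for $\lambda\ge312$ there is no fully polynomial randomized approximation scheme (FPRAS) on planar graphs of maximum degree four, unless $NP=RP$. They also showed that $\log Z(G)$ can be approximated efficiently on planar graphs.

The lattice itself orders much earlier. Series expansions place its transition at $\lambda\approx3.796$ \cite{bet}. Blanca, Galvin, Randall and Tetali \cite{bgrt} proved coexistence for $\lambda>5.3646$, and with Chen they improved this to $\lambda>5.3506$ \cite{bcgrt}. This leaves open the planar form of Sly's theorem: is coexistence on $\Z^2$ by itself enough to make the planar problem hard?

\medskip
\noindent{\bf The first main result}: The answer is yes.

\begin{theorem}\label{thm-hard}
Suppose that the hard-core model on $\Z^2$ with activity $\lambda$ has multiple Gibbs states, and let $\varepsilon>0$. It is NP-hard to approximate $Z(G)$ within a factor $\exp(n^{1-\varepsilon})$ on $n$-vertex planar graphs of maximum degree four. In particular there is no FPRAS unless $NP=RP$. By \cite{bcgrt}, this applies to every $\lambda>5.3506$.
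\end{theorem}

Any future improvement of the coexistence bound therefore improves the hardness bound as well.

\medskip
\noindent{\bf The second main result}: The reduction rests on a description of the model on the cylinder $Q=\Z_M\times\{1,\dots,H\}$, with $M$ even and with free boundary. A \emph{port} is a pair of adjacent vertices in the bottom row. It consists of one even and one odd vertex.

\begin{theorem}\label{thm-gadget}
Suppose that $\Z^2$ has multiple Gibbs states at activity $\lambda$. There are constants $C,c_0>0$ such that, for each $S\ge2$, one can construct in time polynomial in $S$ a cylinder $Q$ with $S$ disjoint ports and the following property. There are numbers $0<b<a<1$ with $a-b\ge c_0$ such that, however one \emph{terminal} is chosen from each port, every occupation pattern $\xi$ of the terminals has probability between
\[
C^{-1}\big(p_+(\xi)+p_-(\xi)\big)\quad\text{and}\quad C\big(p_+(\xi)+p_-(\xi)\big).
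\]
Under $p_+$ the terminals are occupied independently, even ones with probability $a$ and odd ones with probability $b$. Under $p_-$ the roles of $a$ and $b$ are exchanged.
\end{theorem}

\noindent{\bf Techniques}: Gadgets with two phases and nearly independent terminals go back to \cite{sly}, and the use of a cylinder to \cite{gjm}. The analysis in \cite{gjm} is a Peierls argument that bounds contours of all lengths, and this forces $\lambda$ to be large.

The way around short contours comes from \cite{bgrt}, which in turn builds on the fault lines of Randall \cite{randall}. There the two phases are told apart by crossings of a large box. When this test fails the configuration contains a long fault, so the only relevant quantity is the exponential cost of a fault per unit length. We define the phase of the gadget in the same way. Reflections extend a fault in a small box around the whole cylinder, so that again only the asymptotic cost matters. A chain of nested boxes then carries the phase down to a single boundary vertex.

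In \cite{bgrt} the cost of a fault is shown to be positive by counting taxi walks. To reach the whole coexistence region we prove that it is positive whenever there are multiple Gibbs states. For the Ising model the corresponding fact is due to Lebowitz and Pfister \cite{lp}, whose proof uses correlation inequalities that we do not have here. We instead adapt the renormalization of crossing probabilities developed for the random-cluster model by Duminil-Copin, Sidoravicius and Tassion \cite{dst} and by Duminil-Copin and Tassion \cite{dt}. The idea of pushing an interface across a strip, and of joining paths inside a domain made by reflecting them, is taken from those papers.

Section~\ref{sec-back} collects the background and defines the cost of a fault. Section~\ref{sec-hard} deduces Theorem~\ref{thm-hard} from Theorem~\ref{thm-gadget}, which is proved in Section~\ref{sec-gadget}. Section~\ref{sec-tension} shows that the cost is positive.

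\section{Combinatorial background}\label{sec-back}

Throughout, $\lambda$ is fixed, $\kappa=1+\lambda$, and constants may depend on $\lambda$.

\subsection{Spins and boundary conditions}

Give a vertex \emph{spin} $+$ if it is even and occupied, or odd and vacant. Give it spin $-$ otherwise. A boundary condition $\xi$ for a finite set $\Lambda$ is any assignment of spins to the vertices outside $\Lambda$. It forbids the vertices of $\Lambda$ that have an occupied neighbor outside. We write $\mu^\xi_\Lambda$ for the resulting measure on $\Lambda$. The \emph{free} condition $f$ declares all outside vertices vacant.

We use four standard facts; see \cite{bs,ghm}.

\begin{itemize}
\item \emph{Monotonicity.} In terms of spins, $\mu_\Lambda^\xi$ satisfies the FKG inequality and is stochastically increasing in $\xi$.
\item \emph{Symmetry.} A lattice symmetry that preserves parity preserves spins. One that reverses parity reverses all spins.
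\item \emph{Cutting.} Any $k$ vertices are all vacant with probability at least $\kappa^{-k}$. Adding $k$ edges, or replacing the free condition by another along $k$ boundary edges, amounts to conditioning on an event of at least this probability. It therefore divides the partition function by at most $\kappa^k$ and multiplies probabilities by at most $\kappa^k$.
\item \emph{Screening.} Let $U\subseteq\Lambda$. Suppose $\zeta$ equals $+$ at the outer neighbors of $U$ that lie in $\Lambda$, and is at least $\xi$ at those outside $\Lambda$. Then $\mu_U^\zeta$ dominates the restriction of $\mu_\Lambda^\xi$ to $U$. The same holds with signs and inequalities reversed.
\end{itemize}

The measures $\mu_\Lambda^\pm$ converge to the largest and smallest Gibbs states $\mu^\pm$ on $\Z^2$. These are tail trivial and invariant under parity-preserving symmetries. There are multiple Gibbs states exactly when $\mu^+\neq\mu^-$.

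\subsection{Crossings and faults}

A \emph{path} takes nearest-neighbor steps, and a \emph{$*$-path} may also take diagonal steps. A \emph{$+$ crossing} of a rectangle is a path of $+$ spins inside it that joins two opposite sides. We define $-$ crossings and $*$-crossings in the same way. Up to conventions at the ends, $+$ and $-$ crossings are the even and odd bridges of \cite{bgrt}. We say that a rectangle has a \emph{fault} when both signs cross it in the same direction.

By planar duality, a rectangle has either a crossing of a given sign in one direction, or a $*$-crossing of the opposite sign in the other direction. The highest crossing or $*$-crossing of a given sign is determined by the spins on and above it. We may therefore condition on it and apply screening to the region below. The same goes for leftmost and rightmost crossings.

A \emph{symmetric quad} is a simple closed lattice curve, cut into consecutive arcs $A_1,\dots,A_4$, of one of the following two kinds.
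\begin{itemize}
\item The curve is a square enclosing $\ell\times\ell$ vertices, with $\ell$ even, and the arcs are its sides.
\item Reflection in some line $x=x_0+\frac12$, with $x_0\in\Z$, exchanges $A_1$ with $A_4$ and $A_2$ with $A_3$.
\end{itemize}

\begin{lemma}\label{lem-quad}
Let $D$ be the set of vertices enclosed by a symmetric quad, and let $\xi$ be $+$ on $A_1\cup A_3$. With $\mu_D^\xi$-probability at least $1/2$, there is a $*$-path from $A_1$ to $A_3$ whose inner vertices lie in $D$ and have spin $+$.
\end{lemma}

\pf A quarter turn in the first case, and the reflection in the second, reverses parity and exchanges $A_1\cup A_3$ with $A_2\cup A_4$. By monotonicity we may lower $\xi$ to $-$ on $A_2\cup A_4$. At vertices shared by two arcs we choose signs that the symmetry reverses. The event in the lemma now has the same probability as the corresponding event for $-$ spins between $A_2$ and $A_4$. By planar duality at least one of the two occurs. \qed

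\subsection{The cost of a fault}

Let $L$ be even. On $[1,L]\times[1,n]$, write $\mu_n^{st}$ and $Z_n^{st}(L)$ for the measure and partition function with condition $s$ above, condition $t$ below, and the free condition at both ends. The reflection $x\mapsto L+1-x$ reverses all spins. Put
\[
R(L,n)=Z_n^{+-}(L)/Z_n^{++}(L).
\]
Let $E_-$ be the event that all even vertices of the bottom row are vacant, and let $E_+$ be the same event for odd vertices. Then $E_-$ is decreasing, $E_+$ is increasing, and
\begin{equation}\label{eq-R}
R(L,n)=\mu_n^{+f}(E_-)/\mu_n^{+f}(E_+).
\end{equation}

\begin{lemma}\label{lem-cost}
The limit $\tau_n=-\lim_{L\to\infty}L^{-1}\log R(L,n)$ exists and is nonincreasing in $n$. For all even $L$,
\[
\mu_n^{+f}(\text{there is a horizontal $-$ $*$-crossing})\le R(L,n)\le\kappa^ne^{-\tau_nL}.
\]
\end{lemma}

\pf Let $Z$ be either $Z_n^{+-}$ or $Z_n^{++}$. Cutting gives
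\[
Z(L+L')\le Z(L)Z(L')\le\kappa^nZ(L+L').
\]
By Fekete's lemma there is a number $F$ with $e^{FL}\le Z(L)\le\kappa^ne^{FL}$ for all even $L$. This gives the limit and the second inequality. By screening and \eqref{eq-R}, $R(L,n)$ is nondecreasing in $n$.

Let $\mathcal D$ be the crossing event, and condition on the highest $-$ $*$-crossing. Each vertex of the bottom row lies on it or below it. By screening, $E_-$ has conditional probability at least $\mu_n^{-f}(E_-)=\mu_n^{+f}(E_+)$. Hence $\mu_n^{+f}(\mathcal D)\,\mu_n^{+f}(E_+)\le\mu_n^{+f}(E_-)$, which is the first inequality. \qed

By symmetry the lemma applies to every rectangle of even length, in either orientation. We call $\tau=\inf_n\tau_n$ the \emph{surface tension}. The next theorem is proved in Section~\ref{sec-tension}.

\begin{theorem}\label{thm-tension}
If $\Z^2$ has multiple Gibbs states at activity $\lambda$, then $\tau>0$.
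\end{theorem}

\section{Proof of Theorem 1.1}\label{sec-hard}

It is enough to prove hardness for the factor $2$. Indeed, an $\exp(n^{1-\varepsilon})$-approximation for $\lceil(2|V(G)|)^{1/\varepsilon}\rceil$ disjoint copies of $G$ yields a $2$-approximation for $G$.

We reduce from \emph{positive planar 1-in-3 SAT}, which is NP-complete \cite{mr}. An instance has $N$ variables and $m$ clauses, each a set of three variables, together with a plane embedding of the incidence graph. The question is whether some assignment makes exactly one variable true in every clause. We may assume that every variable occurs, so that $N\le3m$.

\subsection{The graph}

Replace each clause by a triangle on its three variables. This gives a plane multigraph. Let $g$ and $k$ be integers to be chosen below, and let $Q$ be the cylinder of Theorem~\ref{thm-gadget} with $S=m(4k+g)$. We build $G$ as follows.
\begin{itemize}
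\item Replace each variable by a copy of $Q$, drawn as an annulus with its bottom row outermost.
\item Replace each side of each triangle by $2k$ parallel edges. Of these, $k$ join even terminals of the two copies and $k$ join odd terminals.
\item For each occurrence of a variable in a clause, attach $g$ new pendant vertices to even terminals of its copy.
\end{itemize}
Every edge end uses its own port, and ports are assigned in the cyclic order of the embedding. Thus $G$ is planar. The bottom vertices of $Q$ have degree three, so $G$ has maximum degree four. Let $G_0$ be the graph built in the same way from a single clause, with the same $Q$, $g$ and $k$.

\subsection{The partition function}

Sample the $N$ copies of $Q$ independently. Then $Z(G)/Z(Q)^N$ is the expectation of a product. The product has a factor $\mathbf 1\{\text{not both ends occupied}\}$ for each edge between copies, and a factor $1+\lambda\mathbf 1\{\text{terminal vacant}\}$ for each pendant vertex. By Theorem~\ref{thm-gadget}, replacing the law of the terminals of every copy by $p_++p_-$ changes the expectation by a factor of at most $C^N$. We may take $C$ to be an integer.

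Fix a sign for each copy, reading $+$ as true. A side of a triangle contributes $((1-a^2)(1-b^2))^k$ if its two signs agree, and $(1-ab)^{2k}$ if they differ. A pendant vertex contributes $1+\lambda(1-a)$ for sign $+$, and $1+\lambda(1-b)$ for sign $-$. Put
\[
\Theta=\frac{(1-ab)^2}{(1-a^2)(1-b^2)}\ge1+c_0^2,\qquad
\Xi=\frac{1+\lambda(1-b)}{1+\lambda(1-a)}\in\Big[1+\frac{\lambda c_0}{\kappa},\ \kappa\Big].
\]
A clause with $j$ true variables contributes a factor $\phi(j)$, where
\[
\phi(0):\phi(1):\phi(2):\phi(3)\;=\;1:\Theta^{2k}\Xi^{-g}:\Theta^{2k}\Xi^{-2g}:\Xi^{-3g}.
\]
Take $k$ to be a constant multiple of $g$ with $(1+c_0^2)^k\ge\kappa^g$. Then $\phi(j)\le\Xi^{-g}\phi(1)$ for every $j\ne1$.

We do not know $\phi(1)$, but we can cancel it, because $Z(G_0)/Z(Q)^3$ lies between $C^{-3}\phi(1)$ and $8C^3\phi(1)$. Set $C_1=8C^6$ and
\[
X=\frac{Z(G)\,Z(Q)^{3m-N}}{Z(G_0)^m}.
\]
If the instance is satisfiable, then $X\ge C_1^{-m}$. If it is not, then each of the $2^N$ assignments has a clause with $j\neq1$, and so $X\le C_1^m\,\Xi^{-g}$.

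Take $g$ to be a constant multiple of $m$ with $(1+\lambda c_0/\kappa)^g\ge(64C_1)^{2m}$. All three graphs then have size polynomial in $m$. Factor-$2$ approximations of their partition functions determine $X$ within a factor $32^m$. The estimate is at least $(32C_1)^{-m}$ in the first case and at most $(128C_1)^{-m}$ in the second, so it decides the instance. An FPRAS would therefore put $NP$ inside $BPP$, which implies $NP=RP$. \qed

\section{Proof of Theorem 1.2}\label{sec-gadget}

By Theorem~\ref{thm-tension} we have $\tau>0$. Fix a power of two $K\ge4+16(\log\kappa)/\tau$. Let $W$ be a power of two, to be chosen of order $S$. Put $H=KW$, and let $M$ be the least power of two with $M\ge\max(KH,4S^2W)$. Write $\pi$ for the hard-core measure on $Q$.

\subsection{Faults are unlikely}

We use the simplest case of the chessboard estimate \cite{fils}. Let $v\le M/2$ be a power of two, and let the event $E$ depend only on columns $x,\dots,x+v$. Let $E_0=E,E_1,\dots,E_{M/v-1}$ be its successive reflections in columns $x+v,x+2v,\dots$. Then
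\begin{equation}\label{eq-chess}
\pi(E)\le\pi(E_0\cap\dots\cap E_{M/v-1})^{v/M}.
\end{equation}
To see this, note that given two antipodal columns, the two halves of $Q$ are independent and have mirror-image laws. By Cauchy--Schwarz, an event $A$ in one half and its reflection $A'$ satisfy $\pi(A)^2\le\pi(A\cap A')$. Repeated doubling gives \eqref{eq-chess}.

For a power of two $w\le W$, let $B(x,w)=[x,x+w]\times[1,Kw]$. Call this box \emph{faulty} if either
\begin{enumerate}
\item[(i)] it has horizontal crossings of both signs, or
\item[(ii)] the wider box $[x,x+2w]\times[1,Kw]$ has vertical $*$-crossings of both signs.
\end{enumerate}

\begin{lemma}\label{lem-fault}
The box $B(x,w)$ is faulty with probability at most $2(Kw)^4e^{-\tau w/2}+e^{-\tau w}$.
\end{lemma}

\pf For (i), fix the four endpoints of the two crossings, in one of at most $(Kw)^4$ ways. Apply \eqref{eq-chess} with $v=w$. If all the reflected events occur, the crossings join up into a $+$ circuit and a $-$ circuit around $Q$. Cut the edges between columns $x-1$ and $x$, at the cost of a factor $\kappa^H$. The resulting $M\times H$ rectangle has horizontal crossings of both signs. They are disjoint, so one lies above the other.

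Suppose that the $+$ crossing is above, and condition on the highest $+$ crossing. By screening and Lemma~\ref{lem-cost}, there is a $-$ crossing below it with probability at most $\kappa^He^{-\tau M}$. The other order is symmetric. Since $2H\log\kappa\le\tau M/2$, each choice of endpoints has probability at most
\[
(2\kappa^{2H}e^{-\tau M})^{w/M}\le2e^{-\tau w/2}.
\]

For (ii), put $v=2w$ and $h=Kw$. If all the reflected events occur, each of the $M/v$ reflected boxes has vertical $*$-crossings of both signs. Form $M/(4v)$ disjoint groups of three consecutive boxes. Take one group and condition on all spins outside it. Replace the condition along its top by the free one, at the cost of a factor $\kappa^{3v+1}$.

Now condition on the leftmost $+$ $*$-crossing of the first box and the rightmost one of the third. A $-$ $*$-crossing of the middle box must lie between them. By screening and Lemma~\ref{lem-cost}, turned through a right angle, it exists with probability at most $\kappa^{3v+1}e^{-\tau h}$. Each group thus contributes a factor of at most $\kappa^{8v}e^{-\tau h}$. By \eqref{eq-chess}, (ii) has probability at most $\kappa^{4w}e^{-\tau Kw/4}\le e^{-\tau w}$. \qed

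If a box is not faulty, then by duality it has a vertical $*$-crossing of exactly one sign. We call this sign its \emph{phase}. Condition (ii) was chosen so that two non-faulty boxes have the same phase in each of the following cases:
\[
B(x,w)\text{ and }B(x+1,w);\qquad B(x,w)\text{ and }B(x,2w).
\]
In both cases, vertical $*$-crossings of the two boxes contain vertical $*$-crossings of $[x,x+2w]\times[1,Kw]$.

Let $\mathcal G_\pm$ be the event that all $M$ boxes $B(x,W)$ are non-faulty and have phase $\pm$. Let $\eta$ be the probability that neither event occurs. Rotating $Q$ by one step shows that $\pi(\mathcal G_+)=\pi(\mathcal G_-)$.

Fix a power of two $w_0\ge2$ such that the bounds of Lemma~\ref{lem-fault} sum to at most $1/100$ over $w=w_0,2w_0,4w_0,\dots$. Put $\beta=\lambda\kappa^{-4}$. By Lemma~\ref{lem-fault} and a union bound, we can choose $W\ge2w_0$ of order $S$ so that
\begin{equation}\label{eq-eta}
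\eta\le\min(1/100,\ \beta^S).
\end{equation}
Then $\pi(\mathcal G_\pm)\ge2/5$ and $MH=O(S^4)$.

\subsection{The phase is visible at the boundary}

Let $t=(x,1)$ be a bottom vertex. For $r\geq1$, let $\nu_r^\pm$ be the measure on $[x-r,x+r]\times[1,H]$ with condition $\pm$ on the left and right, and the free condition above and below. For even $t$ put
\[
a(r)=\nu_r^+(t\text{ is occupied}),\qquad b(r)=\nu_r^-(t\text{ is occupied}).
\]
For odd $t$ the two values are exchanged. By screening, $a(r)$ is nonincreasing and $b(r)$ is nondecreasing. Since $t$ has three neighbors, both lie in $[\beta,1-\beta]$.

For $W\le r\le SW$, let $\mathcal S_\pm(t,r)$ be the event that both $B(x-r-1-W,W)$ and $B(x+r+1,W)$ have vertical $*$-crossings of sign $\pm$. It contains $\mathcal G_\pm$ and is disjoint from $\mathcal G_\mp$. On this event, condition on the leftmost such crossing of the left box and the rightmost one of the right box. The region between them contains the columns $[x-r,x+r]$ and lies within the columns $[x-r-W,x+r+W]$. By screening,
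\begin{equation}\label{eq-sand}
\text{the law on $[x-r,x+r]\times[1,H]$ lies stochastically between $\nu_r^\pm$ and $\nu_{r+W}^\pm$.}
\end{equation}

\begin{lemma}\label{lem-bias}
There is a constant $c_0>0$ such that $a(r)-b(r)\ge c_0$ whenever $W\le r\le SW$.
\end{lemma}

\pf Let $\mathcal V$ be the increasing event that $B(x,w_0)$ has a vertical $+$ $*$-crossing. With probability at least $99/100$, none of the boxes $B(x,w_0),B(x,2w_0),\dots,B(x,W)$ is faulty, and then they all have the same phase. Hence both $\mathcal S_+(t,r)\setminus\mathcal V$ and $\mathcal S_-(t,r)\cap\mathcal V$ have probability at most $1/100+\eta\le1/50$. By \eqref{eq-sand},
\[
\nu_r^+(\mathcal V)\ge19/20,\qquad\nu_r^-(\mathcal V)\le1/20.
\]
Take a monotone coupling of $\nu_r^+$ and $\nu_r^-$. Let $\delta(y)$ be the probability that the two configurations differ at $y$. This is the difference of the two marginals, so it is the same for every monotone coupling. We have shown that $\sum_{y\in B(x,w_0)}\delta(y)\ge9/10$.

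We claim that $\delta(z)\ge\beta\delta(y)$ for adjacent $y,z\in B(x,w_0)$. Consider the following update at a vertex, made with a common coin in both configurations. With probability $1/\kappa$, vacate the vertex. Otherwise, occupy it if it has no occupied neighbor. This preserves both measures and their order.

Apply the update to the neighbors of $z$ other than $y$, and then to $z$. With probability at least $\kappa^{-3}\cdot\lambda/\kappa=\beta$, those neighbors are vacated and we try to occupy $z$. The attempt succeeds exactly in the configurations where $y$ is vacant. So a disagreement at $y$ produces one at $z$, which proves the claim.

The box $B(x,w_0)$ has constant size and contains $t$. Hence $a(r)-b(r)=\delta(t)$ is at least a positive constant. \qed

\subsection{The terminals}

Take the ports $\{(4iSW,1),(4iSW+1,1)\}$ for $0\le i<S$. The difference $a(r)-b(r)$ is nonincreasing and lies in $[0,1]$. So for some $r\in\{W,2W,\dots,SW\}$,
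\[
a(r)-a(r+W)\le1/S\quad\text{and}\quad b(r+W)-b(r)\le1/S.
\]
Put $a=a(r)$ and $b=b(r)$. By Lemma~\ref{lem-bias}, $a-b\ge c_0$. The construction of $Q$ does not require us to know $r$.

Choose the terminals, and let $\mathcal S_\pm$ be the intersection of the events $\mathcal S_\pm(t,r)$ over all terminals $t$. The ranges of columns used for different terminals are disjoint. On $\mathcal S_\pm$, condition on all $2S$ extremal crossings. The terminals are then independent. By \eqref{eq-sand}, each marginal lies in $[\beta,1-\beta]$ and is within $1/S$ of the marginal under $p_\pm$. Since $(1+1/(\beta S))^S\le e^{1/\beta}$, we get
\[
e^{-1/\beta}p_\pm(\xi)\le\pi(\xi\mid\mathcal S_\pm)\le e^{1/\beta}p_\pm(\xi).
\]
The lower bound in the theorem follows because $\pi(\mathcal S_\pm)\ge\pi(\mathcal G_\pm)\ge2/5$. For the upper bound,
\[
\pi(\xi)\le\pi(\xi\mid\mathcal S_+)+\pi(\xi\mid\mathcal S_-)+\eta,
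\]
and $\eta\le\beta^S\le p_+(\xi)$ by \eqref{eq-eta}. \qed

\section{Surface tension: positivity and limits}\label{sec-tension}

It remains to prove Theorem~\ref{thm-tension}. We first show that coexistence forces $n\tau_n\to\infty$. We then show that widening the strip by a constant factor lowers $\tau_n$ by only $O(1/n)$.

\subsection{A consequence of coexistence}

\begin{lemma}\label{lem-start}
If $\mu^+\ne\mu^-$, then $n\tau_n\to\infty$.
\end{lemma}

\pf Let $\ell$ be even. Call a horizontal segment of $\ell$ vertices \emph{low} if its spins sum to at most $0$, and let $\epsilon_\ell$ be the $\mu^+$-probability of this event. The mean spin of a segment under $\mu^+$ equals the occupation probability of an even vertex minus that of an odd vertex. This is positive, since $\mu^-$ is a translate of $\mu^+$ and the two measures are ordered and distinct. By tail triviality, covariances under $\mu^+$ tend to zero with distance. Chebyshev's inequality gives $\epsilon_\ell\to0$.

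Let $L=3\ell J$. Divide $[1,L]\times[1,\ell]$ into $J$ \emph{cells}, each consisting of three $\ell\times\ell$ squares. The segment of a cell is the part of row $\ell/2$ in its middle square. Call a cell \emph{guarded} if both of its outer squares have vertical $+$ $*$-crossings.

Work under $\mu_\ell^{++}$. Given all spins outside an outer square, that square is crossed with probability at least $1/2$, by Lemma~\ref{lem-quad}. On the other hand, given all spins outside a cell, the probability that the cell is guarded and has a low segment is at most $\epsilon_\ell$. Indeed, the region between the two outermost crossings is surrounded by $+$ spins, so its law dominates $\mu^+$. For any $j$ given cells it follows that
\[
4^{-j}\,\mu_\ell^{++}(\text{all $j$ are low})\le\mu_\ell^{++}(\text{all $j$ are low and guarded})\le\epsilon_\ell^{\,j}.
\]
Let $A$ be the decreasing event that at least half of the $J$ segments are low. For large $\ell$, screening and a union bound give
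\[
\mu_{\ell-1}^{++}(A)\le\mu_\ell^{++}(A)\le2^J(4\epsilon_\ell)^{J/2}=(16\epsilon_\ell)^{J/2}.
\]
On $A^c$, at least half of the segments have nonnegative sum. Reflecting in $x\mapsto L+1-x$ therefore gives $\mu_{\ell-1}^{--}(A^c)\le\mu_{\ell-1}^{++}(A)$.

Row $\ell/2$ is the middle row of the strip of height $\ell-1$. Let $\omega$ be an independent set in this row. Let $\psi_s(\omega)$ be the partition function of the rows above it, given $\omega$ and the condition $s$ on top. Reflection in the middle row preserves parity, so
\[
Z^{st}_{\ell-1}(L)=\sum_\omega\lambda^{|\omega|}\psi_s(\omega)\psi_t(\omega).
\]
We also have $Z^{++}_{\ell-1}(L)=Z^{--}_{\ell-1}(L)$. Applying Cauchy--Schwarz on $A$ and on $A^c$,
\[
R(L,\ell-1)=\sum_\omega\sqrt{\mu_{\ell-1}^{++}(\omega)\,\mu_{\ell-1}^{--}(\omega)}
\le\sqrt{\mu_{\ell-1}^{++}(A)}+\sqrt{\mu_{\ell-1}^{--}(A^c)}\le2(16\epsilon_\ell)^{J/4}.
\]
Letting $J\to\infty$ gives $\ell\tau_{\ell-1}\ge\frac1{12}\log\frac1{16\epsilon_\ell}$, which tends to infinity. Since $\tau_n$ is monotone, the lemma follows. \qed

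\subsection{Widening the strip}

Let $n=64u$ with $u$ even, and consider the band $B=\Z\times[16u+1,48u]$. Let $\nu$ be the Gibbs measure on the strip $\Z\times[1,n]$ with condition $+$ above and $-$ below. It is unique because the strip is one-dimensional. It satisfies the FKG inequality and is invariant under $x\mapsto x+u$ and $x\mapsto u-x$. The map $y\mapsto n+1-y$ preserves both $\nu$ and $B$, and it reverses all spins.

\begin{lemma}\label{lem-push}
Let $\mathcal H$ be the event that the rectangle $[1,L]\times[16u+1,48u]$ has a horizontal $+$ $*$-crossing. Then $\nu(\mathcal H)\ge192^{-L/u-1}$.
\end{lemma}

\pf In this proof a \emph{traverse} is a path in $B$ from its bottom row to its top row that meets these rows only at its ends. Put $I_j=[ju,(j+1)u]$. A traverse \emph{starts} (or \emph{ends}) in $I_j$ if its bottom (or top) vertex has $x$-coordinate in $I_j$.

We show that one of the following holds for all $j$:
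\begin{enumerate}
\item[(a)] with probability at least $1/2$, no $-$ traverse ends in $I_j$;
\item[(b)] with probability at least $1/192$, no $-$ traverse starts in $I_j$.
\end{enumerate}
These events are increasing, and at most $L/u+1$ of the intervals $I_j$ cover $[1,L]$. So in either case the lemma follows from the FKG inequality and duality.

Suppose that (a) fails. By the symmetry $y\mapsto n+1-y$, a $+$ traverse starts in $I_0$ with probability more than $1/2$. Let $\mathcal A_j$ be the event that a $+$ $*$-path in $B$ joins $I_j$ to $I_{j+2}$ on the bottom row of $B$. Such a path blocks every $-$ traverse starting in $I_{j+1}$. It therefore suffices to prove that $\nu(\mathcal A_0)\ge1/192$.

Let $d\ge0$ be the least multiple of $u$ such that, with probability at least $1/4$, some $+$ traverse starts in $I_0$ and stays in $\{x\le d+u\}$. By reflection and translation, each of the following objects exists with probability at least $1/4$:
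\begin{itemize}
\item a $+$ traverse that starts in $I_0$ and stays in $\{x\ge-d\}$; let $\Gamma$ be the leftmost one;
\item a $+$ traverse that starts in $I_2$ and stays in $\{x\le d+3u\}$; let $\Gamma'$ be the rightmost one;
\item provided $d\ge u$, a $+$ traverse that starts in $I_{-2}$ and visits $\{x>d-2u\}$.
\end{itemize}
The third item uses the minimality of $d$.

Let $\mathcal W$ be the event that $\Gamma$ and $\Gamma'$ exist and, in case $d\ge8u$, that $\Gamma$ reaches column $x_0=d-2u$. The third traverse either meets $\Gamma$, in which case $\mathcal A_{-2}$ occurs, or lies to its left and so forces $\Gamma$ to reach column $x_0$. By the FKG inequality,
\[
\nu(\mathcal W)+\nu(\mathcal A_{-2})\ge1/64.
\]
We claim that $\nu(\mathcal A_0\mid\mathcal W)\ge1/2$. Since $\nu(\mathcal A_{-2})=\nu(\mathcal A_0)$, the claim gives $3\nu(\mathcal A_0)\ge1/64$, as required.

To prove the claim, condition on $\Gamma$ and $\Gamma'$. If they meet or are $*$-adjacent, then $\mathcal A_0$ occurs. Otherwise let $U$ be the part of $B$ strictly between them. The conditioning reveals nothing inside $U$. We construct a symmetric quad, enclosing a set $D\subseteq B$, with $A_1$ on or to the left of $\Gamma$ and $A_3$ on or to the right of $\Gamma'$.

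\emph{Case $d\le7u$.} The set $U$ lies within the columns $[-7u,10u]$. Let $D$ be a $32u\times32u$ square in $B$ that covers these columns. Let $A_1$ and $A_3$ be the left and right sides of the curve around it.

\emph{Case $d\ge8u$.} Let $\theta$ be the reflection $x\mapsto2x_0+1-x$. Let $\gamma$ be the part of $\Gamma$ from its start to its first vertex $p$ in column $x_0$. The vertex $\theta p$ is adjacent to $p$, so it lies to the left of $\Gamma'$. The other end of $\theta\gamma$ has $x\ge2x_0+1-u>d+3u$, so it lies to the right of $\Gamma'$. Hence $\theta\gamma$ meets $\Gamma'$. Let $z$ be the first point at which it does so, starting from $\theta p$.

Let $A_1$ be the part of $\gamma$ from $p$ to $\theta z$. Let $A_3$ be the part of $\Gamma'$ obtained by walking from $z$ towards the start of $\Gamma'$ until column $x_0+1$ is first reached. This happens because $\Gamma'$ starts in $\{x\le3u\}$. Put $A_2=\theta A_3$ and $A_4=\theta A_1$. The arcs $A_3$ and $A_4$ lie in $\{x\ge x_0+1\}$ and meet only at $z$. Together with the two edges that join their other ends to the mirror images, the four arcs form a symmetric quad.

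In either case, condition also on all spins outside $U\cap D$. Every outer neighbor of $U\cap D$ that lies in $D\cup A_1\cup A_3$ belongs to $\Gamma\cup\Gamma'$, and so has spin $+$. By screening, the law on $U\cap D$ dominates $\mu_D^\xi$, where $\xi$ is $+$ on $A_1\cup A_3$ and $-$ elsewhere. Any $*$-path as in Lemma~\ref{lem-quad} contains a $*$-path from $\Gamma$ to $\Gamma'$ whose inner vertices are $+$ vertices of $U\cap D$. The existence of the latter is an increasing event in $U\cap D$, and it implies $\mathcal A_0$. Lemma~\ref{lem-quad} now gives the claim. \qed

\begin{lemma}\label{lem-widen}
If $128$ divides $n$, then $\tau_n\ge\tau_{3n/4}-340/n$.
\end{lemma}

\pf Under $\mu_n^{+f}$, condition on $\mathcal H$ and on the highest $+$ $*$-crossing that realizes it. By screening, the law below this crossing dominates $\mu^{+f}_{3n/4}$. By \eqref{eq-R},
\[
\mu_n^{+f}(\mathcal H\cap E_-)\le R(L,3n/4)\,\mu_n^{+f}(\mathcal H\cap E_+)\le R(L,3n/4)\,\mu_n^{+f}(E_+).
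\]
The left side equals $\mu_n^{+-}(\mathcal H)\,\mu_n^{+f}(E_-)$. Hence $\mu_n^{+-}(\mathcal H)\,R(L,n)\le R(L,3n/4)$.

By cutting and Lemma~\ref{lem-push}, $\mu_n^{+-}(\mathcal H)\ge\kappa^{-2n}192^{-L/u-1}$. Now let $L\to\infty$, and note that $64\log192<340$. \qed

\noindent{\bf Proof of Theorem~\ref{thm-tension}}: By Lemma~\ref{lem-start} there is an $n_0\ge1536$ with $n_0\tau_{n_0}>1360$. Let $n_{j+1}$ be the largest multiple of $128$ not exceeding $4n_j/3$. Then $n_{j+1}\ge5n_j/4$. Lemma~\ref{lem-widen} and the monotonicity of $\tau_n$ give $\tau_{n_{j+1}}\ge\tau_{n_j}-340/n_{j+1}$. Summing over $j$,
\[
\tau\ge\tau_{n_0}-1360/n_0>0.
\]
\qed

\subsection{Limits of the method}

The number $5.3506$ enters only through the coexistence theorem of \cite{bcgrt}. If the prediction of \cite{bet} is correct, then Theorem~\ref{thm-hard} already covers every activity above roughly $3.796$. We have not proved a converse. Our gadget needs two phases on $\Z^2$, and another planar graph might order at a smaller activity. The complexity of the degree-four planar problem between $27/16$ and the transition of the square lattice is not settled here.

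\end{document}
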